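\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,parskip}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\act}{\mathcal{A}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tom}{\widetilde{\omega}}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\aug}{aug}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\rk}{rank}

\title{Crepant resolutions and the\\ contact geometry of 3-fold links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

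\begin{abstract}
We prove that the contact structure on the link of a normal isolated 3-fold singularity determines whether the singularity has a projective crepant resolution. For compound Du Val singularities we give a numerical test. The rank of the first symplectic cohomology group of the Milnor fibre is the number of exceptional divisors of discrepancy one, and a small resolution exists precisely when this rank equals the second Betti number of the link. Neither result assumes weighted homogeneity or mirror symmetry.
\end{abstract}

\section{Introduction}

\subsection{Links}

Let \(P\in X\) be a normal isolated singularity of a complex 3-fold. Its link \(L\) is a closed 5-manifold, and the complex structure of \(X\) gives it a contact structure \(\xi\). Which features of the birational geometry of \(X\) can be recovered from \((L,\xi)\)?

For surfaces, the fundamental group of the link already recognises smooth points \cite{Mum}. For 3-folds it does not, and McLean showed that the contact structure makes up the difference. His result concerns the minimal discrepancy.

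\begin{thm}[{\cite[Theorem 1.1 and its corollaries]{McL16}}]\label{thm:mclean}
Suppose that two normal isolated singularities have contactomorphic links, with \(H^1(L;\Q)=0\). If one is canonical then so is the other, and their minimal discrepancies agree.
\end{thm}

The minimal discrepancy does not tell us whether the singularity can be removed without changing the canonical class. By a {\em crepant resolution} we mean a resolution \(Y\to X\) for which \(K_Y\) is trivial near the exceptional set. Our main result is that the contact structure detects these.

\begin{thm}\label{thm:main}
Let \(P\in X\) and \(P'\in X'\) be normal isolated 3-fold singularities with contactomorphic links. Then \(X\) has a projective crepant resolution if and only if \(X'\) does.
\end{thm}

The singularities are taken as analytic germs. They need not be hypersurfaces, smoothable or terminal.

\subsection{Compound Du Val singularities}

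An isolated compound Du Val (cDV) singularity is the same thing as a Gorenstein terminal 3-fold singularity \cite[Corollary 5.38]{KM}. Its crepant resolutions are its small resolutions. Let \(V\) be the Milnor fibre. Evans and Lekili \cite{EL} calculated the symplectic cohomology \(\SH^*(V;\C)\) for six families of examples. They conjectured that a small resolution with \(\ell\) exceptional curves exists exactly when the rank is \(\ell\) in each negative degree, and pointed out that the link would then detect small resolutions.

Theorem \ref{thm:main} establishes this consequence. Our second result makes it explicit, using degree one in place of the negative degrees. As in \cite{EL}, the unit has degree zero.

\begin{thm}\label{thm:cdv}
Let \(P\in X\) be an isolated cDV singularity with Milnor fibre \(V\) and link \(L\). Then
\[\dim\SH^1(V;\C)=\#\{\text{exceptional divisors over }P\text{ of discrepancy }1\}.\]
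This number is at least \(b_2(L)\). Equality holds if and only if \(X\) has a small resolution, and the resolution then has \(b_2(L)\) exceptional curves.
\end{thm}

\begin{exm}
The singularities \(xy=zw\) and \(xy=z(z^2+w^3)\) both have link \(S^2\times S^3\). The first has a small resolution, and \(\SH^1\) has rank one. For the second, blowing up \((x,z)\) produces one curve and leaves the singular point \(xy=z^2+w^3\). Each contributes one divisor of discrepancy 1, so \(\SH^1\) has rank two.
\end{exm}

\begin{rmk}
The evidence for the conjecture has come from weighted homogeneous singularities. Besides \cite{EL}, see \cite{APZ} for type \(cA_n\) and the survey \cite{Pet}. Further calculations for links with periodic Reeb flow appear in \cite{GS}. We make no claim here about the ranks in negative degrees.
\end{rmk}

\subsection{Strategy}

A crepant resolution is a weak symplectic filling of the link, in the sense of \cite{MNW}. In Section \ref{sct:vanishing} we show that its degree zero Floer cohomology vanishes. Vanishing of symplectic cohomology was proved by Ritter \cite{Rit} for ADE surfaces and by McLean and Ritter \cite{MR} for isolated quotient singularities. Both use a circle action, which we do not have. We use instead two ideas from \cite{McL20}: subvarieties are stably displaceable, and index bounds allow one to move a boundary.

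If \(X'\) has no projective crepant resolution then its minimal models are singular. Smoothing one of them gives a filling which contains a Lagrangian sphere, so its Floer cohomology is nonzero. This is not yet a contradiction, because Floer cohomology depends on the filling. The main point is that {\em the smoothed minimal model is generic among fillings}. Its differential is a universal polynomial matrix evaluated at algebraically independent elements, so no filling has smaller Floer cohomology. The universal matrix comes from the neck-stretching of Bourgeois and Oancea \cite{BO}; see \cite{CO,Zhou} for earlier results on independence of the filling.

For Theorem \ref{thm:cdv} we count planes which meet a single exceptional divisor in a log resolution. This is in the spirit of \cite{McL16} and of the log PSS map \cite{GP}. Our target manifolds all have dimension six or vanishing first Chern class, and the classical transversality, compactness and gluing theorems suffice throughout.

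\section{Contact forms from resolutions}\label{sct:forms}

In this section \(P=0\in X\subset\C^N\) is an isolated canonical Gorenstein 3-fold singularity. Choose an ideal \(I=(f_1,\ldots,f_m)\), cosupported at \(P\), whose blow-up \(\tX\) is smooth, has a simple normal crossing exceptional divisor \(E=\bigcup E_i\), and makes the maximal ideal locally principal. Write
\[K_{\tX}=\sum a_iE_i,\qquad I\cdot\OO_{\tX}=\OO\Big(-\sum w_iE_i\Big),\qquad a=\min a_i.\]
Every other divisor over \(P\) has discrepancy greater than \(a\). We normalise \(d^c\) so that \(d^c\log|z|^2=d\arg(z)/2\pi\) on \(\C\).

\subsection{K\"ahler forms}

Fix coordinates near each triple point of \(E\) in which \(E=\{z_1z_2z_3=0\}\). Call a K\"ahler form {\em adapted} if it is standard near the triple points and the conormal lines of \(E_i\) and \(E_j\) are orthogonal along \(E_i\cap E_j\).

\begin{lem}\label{lma:adapted}
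Let \(\omega_t\), \(t\in[0,1]\), be K\"ahler forms near \(E\). There are \(C^1\)-small functions \(\psi_t\), smooth in \(t\) and supported in a prescribed neighbourhood of \(E\), such that \(\omega_t+dd^c\psi_t\) is an adapted K\"ahler form. If \(\omega_0\) is adapted, we can take \(\psi_0=0\).
\end{lem}
\begin{proof}
Suppose that \(Q\) vanishes to second order along a compact complex submanifold \(S\), and that \(\omega+dd^cQ\) is positive at the points of \(S\). Cut off \(Q\) by a slowly varying function \(\beta\) of \(\log\operatorname{dist}(\cdot,S)\). Then \(dd^c(\beta Q)-\beta\,dd^cQ\) is as small as we like, so \(\omega+dd^c(\beta Q)\) is K\"ahler.

Apply this first at the triple points, with \(Q\) a potential for the standard form minus \(\omega_t\). Then apply it along each double curve, with \(Q=\operatorname{Re}(b\,s_i\bar s_j)\). Here \(s_i\) is the section defining \(E_i\), and \(b\) cancels the off-diagonal entry of the metric on the normal bundle \(\OO(E_i)\oplus\OO(E_j)\). As \(b\) vanishes near the triple points, these last modifications have disjoint supports.
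\end{proof}

Intersect \(X\) with a small ball and put
\[\Phi=M|z|^2+\phi,\qquad \phi=\beta\log\sum|f_j|^2+\psi,\qquad \theta=d^c\Phi,\qquad\tom=d\theta.\]
Here \(\beta\) is a cut-off function equal to 1 near \(P\), the constant \(M\) is large, and \(\psi\) comes from Lemma \ref{lma:adapted}. Then \(\tom\) extends to an adapted K\"ahler form on \(\tX\).

Both \(|z|^2\) and \(\sum|f_j|^2\) increase along the radial field \(z_i\partial_{z_i}\) near \(E_i=\{z_i=0\}\). So, for a small enough ball and large enough \(M\), the function \(\Phi\) has no critical points off \(E\). Hence, if the boundary of a neighbourhood of \(E\) is transverse to the Liouville field of \(\theta\), it is contactomorphic to the link.

To move such forms to other birational models we use a convex function \(\chi_C\) with \(\chi_C(x)=x\) for \(x\geq-C\), constant for \(x\leq-C-1\). The form
\begin{equation}\label{eq:truncate}
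\omega+dd^c\chi_C(\varphi)=(1-\chi_C')\,\omega+\chi_C'\,(\omega+dd^c\varphi)+\chi_C''\,d\varphi\wedge d^c\varphi
\end{equation}
is (semi)positive if \(\omega\) and \(\omega+dd^c\varphi\) are. It extends smoothly across any locus where \(\varphi\to-\infty\).

\subsection{Positive hypersurfaces}

Given a trivialisation of the canonical bundle, an orbit segment of a Hamiltonian flow has a {\em rotation number}. This is the change in argument of the determinant of the unitary part of the linearised flow, divided by \(\pi\). Up to a universally bounded error, it is additive under concatenation and, on closed orbits, equal to the Conley--Zehnder index \(\mu\). Its homogenisation is the mean index.

\begin{definition}
The boundary of a compact domain \(\{f\leq0\}\) is {\em positive} if the rotation numbers of the orbit segments of \(f\) on it tend uniformly to \(+\infty\) with their length.
\end{definition}

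This depends only on the linearised flow transverse to the characteristics, so not on \(f\). By approximate additivity, it can be checked on segments of a single length. Positivity is therefore open, with uniform constants, under perturbations of the hypersurface and of the symplectic form.

Let \(\rho_i\geq0\) be a function near \(E_i\) which vanishes exactly on \(E_i\), with nondegenerate normal Hessian. Fix a smooth function \(g\) with \(g'<0\) on \([0,2)\), \(g(1)=1\) and \(g=0\) on \([2,\infty)\). Set
\[K_\delta=\Big\{\sum_i g(\rho_i/\delta)\geq1\Big\}.\]

\begin{lem}\label{lma:positive}
Given a compact family of adapted forms, there is a \(\delta_0\) such that \(\partial K_\delta\) is smooth and positive for all of them whenever \(\delta\leq\delta_0\). For \(\tom\), it is also transverse to the Liouville field.
\end{lem}
\begin{proof}
Take points of \(\partial K_\delta\) with \(\delta\to0\), and rescale local coordinates around them by \(\delta^{-1/2}\). Pass to a subsequence and keep the indices \(i\) for which \(E_i\) stays at finite distance. The rescaled symplectic forms converge to a constant form. By orthogonality, it splits off an area form in each of these coordinates \(z_i\). The defining functions converge to \(1-\sum g(Q_i(z_i))\), with \(Q_i\) positive definite quadratic forms. The normalised holomorphic volume forms converge to \(\prod z_i^{a_i}\,dz\).

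The limiting flow turns each \(z_i\) around the origin at a rate \(b_i\geq0\). Since some \(g(Q_i)\) is at least \(1/3\), the sum \(\sum b_i\) is bounded below by a positive constant. The linearised flow is this rotation composed with a shear, so a segment of length \(T\) has rotation number
\begin{equation}\label{eq:rotation}
2T\sum(a_i+1)b_i+O(1).
\end{equation}
Fixing one large \(T\) proves positivity for small \(\delta\). Finally, \(\theta\) converges to \(\sum w_i\,d\arg(z_i)/2\pi\), which is positive on the flow. This is the transversality statement.
\end{proof}

\subsection{The orbits of least index}

We refine the construction of \cite[Section 5]{McL16}. Number the components so that \(E_1,\ldots,E_k\) are those with \(a_i=a\). For \(i\leq k\), choose a point \(p_i\in E_i\) on no other component.

\begin{prop}\label{prop:form}
For small \(\epsilon>0\), put \(\hbar=\epsilon^2/10\). There is a neighbourhood \(K\) of \(E\) in \((\tX,\tom)\) with contact boundary \((L,\alpha)\), contactomorphic to the link, such that:
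\begin{enumerate}
\item[(a)] \(L\) is positive and \(\alpha\) is nondegenerate.
\item[(b)] Every Reeb orbit has \(\mu\geq2a\), with equality for exactly \(k\) orbits \(\gamma_1,\ldots,\gamma_k\). These are simple.
\item[(c)] There are Darboux coordinates \((\zeta_0,\zeta)\in\C\times\C^2\) near \(p_i\), defined for \(|\zeta|\leq2\epsilon\), with \(E_i=\{\zeta_0=0\}\),
\[K=\{|\zeta_0|^2\leq\delta+\kappa|\zeta|^2\},\qquad \alpha=(w_i+|\zeta_0|^2)\,d\vartheta+d^c|\zeta|^2,\qquad\vartheta=\arg(\zeta_0)/2\pi,\]
and \(\gamma_i=L\cap\{\zeta=0\}\). Here \(\delta<\hbar/2\), and \(\kappa>0\) can be taken arbitrarily small once \(\delta\) is fixed.
\end{enumerate}
\end{prop}
\begin{proof}
An orthogonal normal crossing symplectic divisor has commuting Hamiltonian circle actions, the \(i\)th defined near \(E_i\) and rotating its normal bundle \cite[Lemma 5.14]{McL12}, \cite[Proposition 2.7]{BSV}. Take the \(\rho_i\) to be their moment maps. Choose equivariant Darboux charts at the \(p_i\), with \(\rho_i=|\zeta_0|^2\), and then choose \(\delta\) small.

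In such a chart, \(\theta\) differs from the 1-form in (c) by an exact form. Cut off its primitive with an invariant function to make the two agree near \(p_i\). Both are positive on \(\partial_\vartheta\), so this does not change the contact structure of \(\partial K_\delta\) up to isotopy.

A closed orbit on \(\partial K_\delta\) winds \(v_j\geq0\) times around each \(E_j\). As in \eqref{eq:rotation}, its mean index is \(2\sum(a_j+1)v_j\). After a small perturbation, long orbits have large index by positivity, and the others are close to closed orbits of \(\partial K_\delta\). In dimension five \(\mu\) is within 2 of the mean index, so these satisfy
\[\mu\geq2\sum(a_j+1)v_j-2.\]
This exceeds \(2a\) except for orbits which wind once around a single \(E_i\), with \(i\leq k\). Those orbits fill \(B_i=\{\rho_i=\delta,\ \rho_j\geq2\delta\text{ for }j\neq i\}\), and \(B_i/S^1\) is a connected 4-manifold with corners.

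Near \(B_i\), replace \(\partial K_\delta\) with the hypersurface
\[\rho_i=\delta\,g^{-1}\Big(1-\sum_{j\neq i}g(\rho_j/\delta)\Big)+\kappa F_i.\]
Here \(F_i\) is invariant under the \(i\)th circle. Near and beyond \(\partial B_i\) it equals \(\sum_{j\neq i}g(\rho_j/2\delta)\) plus a constant. By connectedness, we can extend it to a Morse function on \(B_i/S^1\) with only one local minimum, and arrange that \(F_i=|\zeta|^2\) in the chart. We cut off \(F_i\) a little way beyond \(B_i\).

Near \(B_i\), the new flow descends to a \(C^1\)-small vector field on the circle quotient. Its closed orbits of bounded period are constant. So the Reeb orbits in question correspond to the critical points of \(\rho_i\) on the quotient. There are none near \(\partial B_i\), where the right-hand side strictly decreases in some \(\rho_j\). In the interior they correspond to the critical points of \(F_i\).

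At a critical point of Morse index \(m\), the linearised flow is the circle action followed by the short-time flow of minus the Hessian. Thus \(\mu=2(a+1)+(m-2)=2a+m\), which gives (b). To get (a), take \(\kappa\) irrational and make a further small generic perturbation outside the charts.
\end{proof}

\subsection{Small planes}

In the chart at \(p_i\), put
\[r=\frac{w_i+|\zeta_0|^2-\kappa|\zeta|^2}{w_i+\delta},\qquad y=\zeta/\sqrt r.\]
The Liouville form becomes \(r\alpha\), with \(\alpha=(w_i+\delta+\kappa|y|^2)\,d\vartheta+d^c|y|^2\). After attaching \([1,\infty)\times L\) to \(K\) we obtain a {\em tube} \(N_i=\{|y|\leq\epsilon\}\), which contains the plane \(\Pi_i=\{y=0\}\).

Let \(b\) be the 1-form \(d\vartheta\), cut off so that it vanishes near \(E_i\) and is unchanged for \(r\geq1\). Set
\[\nabla y=dy+2\pi\sqrt{-1}\,\kappa\,b\,y,\qquad \sigma=\frac{\sqrt{-1}}{2\pi}\sum_j\nabla y_j\wedge\overline{\nabla y_j}.\]
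On the end, \(\nabla y\) annihilates \(\partial_r\) and the Reeb field \(R\), and \(\sigma=d\alpha\). Choose an almost complex structure \(J\) on \(N_i\) which is cylindrical on the end and makes \(\nabla y\) complex linear.

When \(\kappa=0\), the form \(\tom\) equals \(r\sigma\) on the symplectic complement of the fibres of \(y\), and we take \(J\) to preserve this complement. For small \(\kappa\) we can therefore arrange that \(J\) is tame and that
\begin{equation}\label{eq:tube}
\sigma\leq3\omega,\qquad \kappa|db|\leq\omega
\end{equation}
on complex lines in \(N_i\cap K\), for every \(\omega\) close to \(\tom\).

Now let \((F_0,\omega)\) be any compact symplectic manifold with boundary \(L\) which contains \(N_i\cap K\), with \(\omega\) close to \(\tom\) there. Extend \(J\) over \(F_0\cup([1,\infty)\times L)\), tame on \(F_0\) and cylindrical on the end. For a curve \(u\), put
\[\area(u)=\int_{u^{-1}(F_0)}u^*\omega+\int_{u^{-1}\{r\geq1\}}u^*d\alpha.\]

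\begin{lem}\label{lma:plane}
The only holomorphic plane asymptotic to \(\gamma_i\) with area at most \(\hbar\) is \(\Pi_i\), and it is regular. After a small perturbation of \(J\) on \(F_0\) there is still exactly one such plane.
\end{lem}
\begin{proof}
Let \(u\) be a plane asymptotic to \(\gamma_i\), and let \(D\) be the component of \(u^{-1}(N_i)\) containing the puncture. On \(D\), the map \(y\circ u\) is a holomorphic section of a Hermitian bundle with curvature form \(\kappa\,db\). Suppose it is nonzero, and put \(f=|y\circ u|^2\). Then
\[dd^cf=u^*\sigma+\kappa f\,u^*db,\qquad dd^c\log f\geq\kappa\,u^*db.\]
In a coordinate \(x\) at the puncture, \(e^{2\pi\sqrt{-1}\kappa\vartheta}y\) is \(x^{-\kappa}\) times a holomorphic function, and it tends to zero. So \(\log f\) has Lelong number at least \(1-\kappa\) there. We may assume that \(\epsilon^2\) is a regular value of \(f\). Stokes' theorem and \eqref{eq:tube} give
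\[4\area(u)\geq\int_Ddd^cf=\epsilon^2\int_{\partial D}d^c\log f\geq\epsilon^2\big(1-\kappa-\area(u)\big).\]
Hence \(\area(u)>\hbar\).

The normal Cauchy--Riemann operator of \(\Pi_i\) has index zero. For a nonzero element of its kernel, the same calculation with \(D=\C\) would give \(\kappa\leq-(1-\kappa)\). So \(\Pi_i\) is regular.

The area estimate also applies to spheres which meet \(\Pi_i\). It applies as well to nontrivial curves in the symplectisation with positive end \(\gamma_i\), since further ends in the tube only add to the Lelong numbers. Thus \(\Pi_i\) is the only building of area at most \(\hbar\) asymptotic to \(\gamma_i\). The last statement follows by compactness.
\end{proof}

\section{Floer cohomology of weak fillings}\label{sct:floer}

Fix \((L,\alpha)\) as in Proposition \ref{prop:form}. The map \(H^j(\tX;\Q)\to H^j(L;\Q)\) is onto for \(j\leq2\) \cite{GM}. Canonical singularities are rational, so \(H_1(L;\Z)\) is finite.

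Fix a cylindrical \(J\) which is the one chosen above on the tubes and is generic elsewhere. A curve in the symplectisation whose only positive end is \(\gamma_i\) is somewhere injective. If it stays in the tube it has zero \(d\alpha\)-area, so it is a trivial cylinder. All the others are therefore regular and have index at least one.

\subsection{Fillings}

Fix a large number \(\lambda\) which is not a Reeb period.

\begin{definition}\label{def:filling}
A {\em filling} is a simply-connected symplectic 6-manifold \(F=F_0\cup([1,\infty)\times L)\), with \(F_0\) compact and \(c_1(F)=0\), such that \(\omega=d(r\alpha)+\eta\) on the end. Here \(\eta\) is a small closed 2-form on \(L\) which vanishes near the Reeb orbits of period at most \(4\lambda\).
\end{definition}

Small means that \(\omega\) tames \(J\), that the levels of \(r\) are positive, and that 1-periodic orbits of a function \(h(r)\) at levels where \(h'\geq\lambda\) have mean index greater than 6. By positivity, for large \(\lambda\) these conditions hold for all \(\eta\) near zero. The vanishing condition is easy to arrange, since a closed 2-form is exact near a circle.

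We count a curve of class \(A\) with weight \(q^AT^{\omega(A)}\). The coefficient field \(\Lambda\) consists of Novikov series in \(T\) over the fraction field of the group ring \(\Q[H_2(F;\Q)]\), with exponents in the group generated by the areas \(\omega(A)\). To define \(A\), we cap the orbits on the end by fixed rational 2-chains in \(L\), with denominator \(|H_1(L;\Z)|\).

Because of \(\eta\), the Hamiltonian vector field \(Z_H\) of \(H=\lambda r\) is not quite \(\lambda R\). To retain the maximum principle we use the equation
\[\partial_su+J(\partial_tu-Z)=0,\]
with input at \(s=+\infty\), where \(H=\lambda r+\text{const}\) and \(Z=\lambda R\) at infinity. We require that every loop \(x\) satisfy
\begin{equation}\label{eq:pseudo}
\|Z-Z_H\|\leq c\,\|\dot x-Z\|.
\end{equation}
These are \(L^2\) norms over the part of \(x\) in a region \(\{r\geq r_0\}\) whose interior contains the support of \(Z-Z_H\). For small \(c\), the action of \(H\) then decreases along solutions at a rate of at least \(\frac12\|\partial_su\|^2\).

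The simplest choice is to interpolate from \(Z_H\) to \(\lambda R\) far out in the region where \(H\) is linear. There \(Z-Z_H\) is small, while \(\|\dot x-Z\|\) is bounded below because \(\lambda\) is not a period. So \eqref{eq:pseudo} holds, whatever \(H\) does further inside.

With this energy inequality, the construction of \cite{HS} gives \(\Z\)-graded groups \(\HF^*(F)\) over \(\Lambda\). If the data vary over a bounded \(s\)-interval, the term \(Z-Z_H\) adds only \(O(\sqrt{\mathcal E})\) to the usual bound for the energy \(\mathcal E\). So continuation and PSS maps are defined as usual, and \(\HF^*(F)\) is independent of the data of slope \(\lambda\).

\subsection{A universal differential}\label{sct:universal}

Let \(\RR\) be the polynomial ring over \(\Q[H_2(L;\Q)]\) with one variable \(t_i\) for each Reeb orbit of index zero. These orbits are \(\gamma_1,\ldots,\gamma_k\) if \(a=0\), and there are none if \(a>0\). A filling with generic \(J\) determines a homomorphism
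\[\aug_F\colon\RR\to\Lambda.\]
It sends \(q^A\) to \(q^AT^{\omega(A)}\), and \(t_i\) to the weighted count of holomorphic planes in \(F\) asymptotic to \(\gamma_i\). These planes are somewhere injective and rigid. The proof below shows that finitely many have \(\omega(A)\) below any given bound.

\begin{prop}\label{prop:universal}
There are maps of finitely generated free \(\RR\)-modules \(C^{-1}\xrightarrow{d^{-1}}C^0\xrightarrow{d^0}C^1\) such that, for every filling \(F\),
\[\dim\HF^0(F)=\rk C^0-\rk\aug_F(d^{-1})-\rk\aug_F(d^0).\]
In particular, if \(\aug_F\) is injective then \(\dim\HF^0(F)\leq\dim\HF^0(F')\) for every filling \(F'\).
\end{prop}
\begin{proof}
{\em Step 1: the matrices.} On the symplectisation \((0,\infty)\times L\), take a function \(h(r)\) which vanishes for \(r\leq1\), descends in a \(C^2\)-small dip to a minimum at \(r=2\), is convex on \([2,3]\), and has slope \(\lambda\) for \(r\geq3\). Perturb it near its nonconstant orbits, and by a Morse function on \(L\) near \(r=2\). Call the result \(H\).

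The orbits of \(H\) in \(r>1\) are nondegenerate, and we call them {\em outer}. Their exact actions \(\act(x)=\int H-\int x^*(r\alpha)\) lie in \((-4\lambda,0)\). Let \(C^j\) be the free module on the outer orbits of degree \(j\). Make a generic \(t\)-dependent perturbation of \(J\) in \(1<r<3\).

Consider Floer cylinders in the symplectisation with input \(x_+\), output \(x_-\), and freely moving negative punctures asymptotic to Reeb orbits \(\gamma\). They form manifolds of dimension
\begin{equation}\label{eq:index}
\deg x_--\deg x_+-\sum\mu(\gamma).
\end{equation}
Translation acts freely except on stationary cylinders. So when \(\deg x_-=\deg x_++1\), all the punctures have index zero. We define \(d^j\) by counting these cylinders up to translation, with weight \(\pm q^A\) times a factor \(t_i\) for each puncture at \(\gamma_i\). The argument of Step 3, applied in the symplectisation, shows that the count is finite.

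{\em Step 2: estimates.} For large \(\nu\), put \(H_\nu=\nu H(r/\nu,\cdot)\) on \(F\), extended by zero. Let \(Z\) be its Hamiltonian vector field for the exact form \(d(r\alpha)\). We call \(\{r\leq\nu\}\cup F_0\) the {\em plateau}.

We first check \eqref{eq:pseudo}, with \(r_0=\nu/2\) and the metric scaled by \(1/\nu\). The difference between the two vector fields is \(O(1/\nu)|Z|\), and it is supported over \(\operatorname{supp}\eta\). So it is enough to show that
\begin{equation}\label{eq:loop}
\int_{x(t)\in\operatorname{supp}\eta}|Z|^2\,dt\leq C\|\dot x-Z\|^2.
\end{equation}
The linear region was dealt with above, and elsewhere this is clear unless the right-hand side is small. In that case \(x\) is close to a nonconstant orbit, where \(\eta=0\), or to a zero of \(Z\). Near its zeros \(Z\) is \(C^1\)-small. In a chart, the mean of \(Z\circ x\) is then at most \(\|\dot x-Z\|\), and its oscillation is at most a small multiple of \(\|\dot x-Z\|+\|Z\|\). This proves \eqref{eq:loop}.

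Let \(u\) be a solution between outer orbits. Write \(\ell(\rho)\geq0\) for the integral of \(\alpha\) over its slice at \(r=\rho\leq\nu\); this increases with \(\rho\). By Stokes' theorem,
\begin{equation}\label{eq:stokes}
\text{(scaled exact energy of \(u\) in \(r\geq\nu\))}+\ell(\nu)=\act(x_-)-\act(x_+)<4\lambda.
\end{equation}
Apply the same identity to part of \(u\), with a nearly constant loop on the plateau in place of \(x_+\). The right-hand side would be negative, so \(u\) passes through no such loop. Solutions between outer orbits can therefore break only along outer orbits.

Next we claim that
\begin{equation}\label{eq:eta}
\Big|\int_{u^{-1}\{r\geq1\}}u^*\eta\Big|\leq C\|\eta\|_{C^0},
\end{equation}
where \(C\) depends on \(\operatorname{supp}\eta\) but not on \(u\), \(\nu\) or \(F_0\). In \(r\geq\nu\) this follows from \eqref{eq:loop} and \eqref{eq:stokes}.

Divide the neck \(1\leq r\leq\nu\) into slabs of unit length in \(\log r\). As \(\ell<4\lambda\), the cylindrical area of \(u\) in each slab is bounded, and so is the total \(d\alpha\)-area. If the \(d\alpha\)-area in three consecutive slabs is small enough, then \(u\) misses \(\operatorname{supp}\eta\) in the middle one. Otherwise, target-local compactness for curves of bounded area and genus \cite{Fish} would produce a cylinder over a closed orbit of period at most \(4\lambda\) which meets \(\operatorname{supp}\eta\). So only a bounded number of slabs contribute, which proves \eqref{eq:eta}. The same proof applies to planes asymptotic to the \(\gamma_i\).

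It follows that \(\omega(A)\) differs from the area of \(u\) in \(F_0\) by a uniformly bounded amount.

{\em Step 3: the limit.} Take nonstationary solutions between outer orbits, possibly with sphere bubbles attached, such that \(\deg x_--\deg x_+\leq1\), \(\omega(A)\) is bounded above, and \(\nu\to\infty\). Step 2 bounds the Hofer energy on the end and the area in \(F_0\), so a subsequence converges to a building \cite{BEHWZ}.

A top-level component with an output must also have an outer input, since otherwise \eqref{eq:stokes} would give it negative energy. So the top level is a chain of punctured cylinders. By \eqref{eq:index} there is just one, \(\deg x_-=\deg x_++1\), and every puncture is at some \(\gamma_i\) of index zero.

A nontrivial curve in the symplectisation below such a puncture would have index \(-\sum\mu\leq0\), which is impossible. Each puncture is therefore capped by a plane in \(F\). There are no sphere bubbles: simple spheres are rigid, and generically they miss rigid planes.

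These buildings are regular, so they can be glued, as in \cite[Proposition 5]{BO}. We conclude that, modulo any fixed power of \(T\) and for large \(\nu\), the solutions are regular and are counted by \(\aug_F(d^j)\). In the same range there are no nonstationary solutions with \(\deg x_-\leq\deg x_+\).

{\em Step 4: ranks.} The pair \((F_0,L)\) is 1-connected, so it has a handle decomposition without 0- or 1-handles \cite{Wall}. Perturb \(H_\nu\) on the plateau by a small multiple of a corresponding Morse function, decreasing in \(r\) near the edge, and add its \(\omega\)-Hamiltonian field to \(Z\). This preserves \eqref{eq:pseudo} and creates only generators of degree at least 2.

By Steps 2 and 3, if this perturbation and an accompanying perturbation of \(J\) tend to zero fast enough, then the Floer differentials \(d_\nu^j\) converge \(T\)-adically to \(\aug_F(d^j)\) for \(j=-1,0\). We must check that the rank does not drop in the limit.

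For \(\nu\) beyond some \(\nu_0\), there are no nonstationary broken or bubbled solutions with \(\omega(A)\leq0\) between outer orbits of equal degree. By compactness, the continuation map between nearby values of \(\nu\), with small enough perturbations, is the identity modulo positive powers of \(T\) in degrees at most 1. The same holds for composites of such maps. Hence the least valuation of the minors of \(d_\nu^j\) of each size is independent of \(\nu\geq\nu_0\), and the limit has the same rank.

The last statement holds because specialising a matrix cannot increase its rank.
\end{proof}

\subsection{Lagrangian spheres}

\begin{lem}\label{lma:sphere}
If a filling \(F\) contains a Lagrangian 3-sphere \(S\) in the interior of \(F_0\), then \(\HF^0(F)\neq0\).
\end{lem}
\begin{proof}
For any \(B\) there is a tame almost complex structure for which \(S\) bounds no nonconstant discs of area at most \(B\). This is the argument of Viterbo and Eliashberg \cite[Section 1.7]{EGH}. Stretch the neck along a small unit cotangent bundle of \(S\), for a generic nearly round metric. All its Reeb orbits have \(\mu\geq2\). A limit of discs would have a component outside the neck with only negative punctures. The underlying simple curve has index \(-\sum\mu<0\), so generically it does not exist.

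Fix a Floer complex for \(F\), and let \(e\) be the PSS cocycle representing the unit. Define \(\Psi\colon CF^0\to\Lambda\) by counting half-cylinders with boundary on \(S\) which send a fixed boundary point to a fixed point of \(S\). Along the boundary, use the almost complex structure just found.

There is no disc bubbling below area \(B\), so \(\Psi\circ d\equiv0\) modulo \(T^{B-C}\), with \(C\) independent of \(B\). Gluing on the PSS cap and turning off the Hamiltonian shows that \(\Psi(e)\) counts holomorphic discs through the point, to the same order. Only the constant disc contributes, so \(\Psi(e)\equiv\pm1\). If \(e=dx\), these statements contradict each other for large \(B\).
\end{proof}

\section{Vanishing for crepant resolutions}\label{sct:vanishing}

\begin{thm}\label{thm:vanishing}
Suppose that \((L,\ker\alpha)\) is contactomorphic to the link of a singularity which has a projective crepant resolution. Then \((L,\alpha)\) has a filling \(F\) with \(\HF^0(F)=0\).
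\end{thm}

The singularity here need not be the one from which \(\alpha\) was constructed.

\subsection{Heavy domains}

Let \(F\) be a filling for which \([\omega]\) is a multiple of a rational class, and suppose that \(0\neq e\in\HF^0(F)\). Fix a large \(\nu\). Call \(H\) {\em admissible} if it equals \(\lambda r+\text{const}\) for \(r\geq2\nu\), and take \(Z=Z_H\) for \(r\leq3\nu\). Sublevel sets of \(r\) are understood to contain \(F_0\).

The action of a cochain is the least action of its terms. Let \(c(H)\) be the supremum of the actions of the cocycles representing \(e\). This spectral invariant satisfies
\[c(H)\leq c(H')+\max(H-H'),\]
so it extends to degenerate \(H\). It is the action of a capped orbit of mean index at most 6. The actions of \(H\) form a closed nowhere dense set. Hence \(c\) is constant along a path of Hamiltonians if the actions of the orbits of mean index at most 6 do not change.

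Borrowing a word from \cite{EP}, we call a compact set \(K\subset\{r\leq\nu\}\) {\em heavy} if \(c\) is bounded above on the admissible autonomous \(H\) with \(H|_K\leq0\). A set which contains a heavy set is heavy.

\begin{lem}\label{lma:heavy}
\begin{enumerate}
\item[(a)] The domain \(\{r\leq\nu\}\) is heavy.
\item[(b)] Heaviness is preserved in a smooth family of domains with positive boundaries.
\item[(c)] If \(K\) is heavy then \(K\times S^1\) cannot be displaced by a Hamiltonian isotopy compactly supported in \(\{r<\nu\}\times T^*S^1\).
\end{enumerate}
\end{lem}
\begin{proof}
(a) Consider functions \(h(r)\) which vanish for \(r\leq\nu/3\), agree with a fixed convex function for \(r\leq\nu/2\), have slope at least \(\lambda\) for \(r\geq\nu/2\), and have slope \(\lambda\) for \(r\geq\nu\). They form a convex set and have the same orbits of mean index at most 6. So \(c\) is constant on them. Every admissible \(H\) which is nonpositive on \(\{r\leq\nu\}\) lies below one of them.

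(b) Fix an admissible \(H_0\geq0\) which vanishes for \(r\leq3\nu/2\). Let \(f\) define one domain of the family, and choose \(\tau\) so that the levels \(|f|\leq2\tau\) are regular and positive. Nearby domains lie between \(K^-=\{f\leq-\tau\}\) and \(K^+=\{f\leq\tau\}\). It suffices to show that if \(K^+\) is heavy then so is \(K^-\).

Choose \(\lambda_0\) so that orbits of \(h(f)\) at levels with \(h'\geq\lambda_0\) have mean index greater than 6. Consider profiles \(h\) which rise from 0 to \(N\) across \([-2\tau,2\tau]\), have slope at least \(\lambda_0\) on \([-3\tau/2,3\tau/2]\), and have a prescribed derivative outside this interval. As in (a), \(c(H_0+h(f))\) depends only on \(N\).

One such profile is bounded on \(K^+\) independently of \(N\), so these numbers are bounded above. Another is at least \(N-O(1)\) outside \(K^-\). For large \(N\), it dominates any given admissible \(H\) with \(H|_{K^-}\leq0\). Thus \(K^-\) is heavy.

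(c) Suppose that a Hamiltonian \(Q\) displaces \(K\times S^1\), and hence a neighbourhood \(U\times U'\). Embed a large annulus from \(T^*S^1\) in a torus \(T^2\). Take \(0\leq\beta\leq1\) on \(F\), equal to 0 on \(K\) and to 1 outside \(U\). Take a similar function \(\beta'\) for \(S^1\subset U'\), depending only on the cotangent coordinate and with critical values 0 and 1 only.

The contractible orbits of \(N\beta'\) are constant, so by continuity its spectral invariant for the unit is zero. Spectral invariants add under tensor products of filtered complexes \cite[Section 5]{EP}. So on \(F\times T^2\), for the class \(e\otimes1\),
\[c(H_0+N\beta+N\beta')=c(H_0+N\beta)\leq O(1).\]
On the other hand, \(N\beta+N\beta'\geq N-NG\), where \(G=(1-\beta)(1-\beta')\) is displaced by \(Q\). Composing the flow of \(-NG\) with that of \(H_0+Q\) gives fixed points and actions which are independent of \(N\). Therefore \(c(H_0-NG)\) is bounded, and the left-hand side above is at least \(N-O(1)\). This is a contradiction.
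\end{proof}

\subsection{Proof of Theorem \ref{thm:vanishing}}

Let \(Y\to X\) be the crepant resolution. Replacing \(X\) by its complex conjugate if necessary, we may assume that the contactomorphism preserves coorientations. Apply Section \ref{sct:forms} to \(X\), with \(\tX\) dominating \(Y\). Let \(U\subset Y\) be the preimage of the small ball. It is simply-connected \cite{Tak}.

Attach the positive symplectisation of \(\partial U\) to obtain a manifold \(F\). It contains a hypersurface on which \(\theta\) restricts to a large constant multiple of \(\alpha\). After rescaling, this gives coordinates \([1,\infty)\times L\) on the end of \(F\).

Choose a K\"ahler form \(\eta\) on \(U\) with rational class. Extend it to a closed form on \(F\) which, for \(r\geq1\), is pulled back from \(L\) and vanishes near the orbits of period at most \(4\lambda\). By Lemma \ref{lma:adapted} there are functions \(\psi_\tau\), \(\tau\in[0,1]\), with \(\psi_0=0\), such that \(\tom+\tau\eta+dd^c\psi_\tau\) is adapted. Take \(\delta_0\) for this family from Lemma \ref{lma:positive}. On \(U\), put
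\[\omega^\flat=M\,dd^c|z|^2+\tau\eta,\qquad\omega=\omega^\flat+dd^c\chi_C(\phi+\psi_\tau),\]
with \(C\) so large that the truncation takes place inside \(K_{\delta_0}\). By \eqref{eq:truncate}, both forms are K\"ahler when \(\tau>0\). Extend \(\omega\) by \(d\theta+\tau\eta\).

Flowing \(\partial K_{\delta_0}\) along the Liouville field of \(\theta\) gives a compact family of positive hypersurfaces, the last of which encloses \(\{r\leq1\}\). Fix \(\tau>0\) so small that these remain positive for \(\omega\) and that \((F,\omega)\) is a filling.

Suppose that \(\HF^0(F)\neq0\). By Lemma \ref{lma:heavy}(a) and (b), the domain \(\{r\leq1\}\) is heavy. Hence so is the last domain of our family, and hence so is \(K_{\delta_0}\).

McLean \cite[Corollary 6.21]{McL20} proves that a compact subvariety of positive codimension in a K\"ahler manifold is stably displaceable: its product with \(S^1\) can be displaced in the product with \(T^*S^1\). So the fibre of \(Y\) over \(P\) has a neighbourhood \(O\) which is stably displaceable in the interior of \((U,\omega^\flat)\). We will move a heavy domain into \(O\).

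Let \(\beta\) be a cut-off function supported in \(O\) and equal to 1 near the fibre. For small \(c>0\), the form \(\omega^\flat+dd^c(c\beta\phi)\) is K\"ahler on \(\tX\). By convexity and Lemma \ref{lma:adapted}, there is a path \(\varphi_t\) from \(\varphi_0=\phi+\psi_\tau\) to a function \(\varphi_1\) supported in \(O\), such that every \(\omega^\flat+dd^c\varphi_t\) is an adapted K\"ahler form on \(\tX\). Each \(\varphi_t\) tends to \(-\infty\) along \(E\).

Choose \(\delta\leq\delta_0\) so that \(K_\delta\subset O\) and \(\partial K_\delta\) is positive for all \(t\). Choose \(C'\geq C\) so that truncation at \(C'\) takes place inside \(K_\delta\). Now perform three deformations in turn:
\begin{itemize}
\item increase \(C\) to \(C'\);
\item shrink \(K_{\delta_0}\) to \(K_\delta\);
\item follow the forms \(\omega^\flat+dd^c\chi_{C'}(\varphi_t)\) from \(t=0\) to \(t=1\).
\end{itemize}
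The boundary of the domain stays positive. The symplectic form changes only by \(dd^c\) of functions compactly supported in the interior of \(U\). By Moser's theorem and Lemma \ref{lma:heavy}(b), \(K_\delta\) is heavy for \(\omega^\flat+dd^c\chi_{C'}(\varphi_1)\).

A Moser isotopy supported in \(O\) takes this form to \(\omega^\flat\). So \(O\) contains a heavy domain for \(\omega^\flat\), contrary to Lemma \ref{lma:heavy}(c).\qed

\section{Proof of Theorem \ref{thm:main}}

We now construct the generic filling.

\begin{prop}\label{prop:generic}
Let \(P\in X\) be an isolated canonical Gorenstein 3-fold singularity with no projective crepant resolution. For a suitable \(\alpha\) as in Proposition \ref{prop:form}, there is a filling \(F\) which contains a Lagrangian sphere in the interior of \(F_0\) and for which \(\aug_F\) is injective.
\end{prop}
\begin{proof}
{\em Step 1: a minimal model.} The group \(H^2(L;\Q)\) is a quotient of \(H^2(\tX;\Q)\). Since the singularity is rational, it is therefore spanned by classes of Weil divisors on the germ. By Artin approximation \cite{Art}, we can choose an algebraic representative of the germ on which a spanning set is algebraic.

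Let \(Y\to X\) be a projective crepant morphism with \(Y\) terminal and \(\Q\)-factorial \cite[Theorems 6.23 and 6.25]{KM}. Its exceptional divisors are the \(E_i\) with \(a_i=0\). Its singular points are isolated cDV points. These have simply-connected links, so every Weil divisor on \(Y\) is Cartier.

Write \(I\cdot\OO_Y=\OO(-D)\cdot\mathfrak b\), where \(D\) is exceptional and the zero locus \(\Sigma\) of \(\mathfrak b\) has codimension at least two. The linear system of \(-D\) has no fixed divisor. So after finitely many flops \cite[Section 6.2]{KM}, we may assume that \(-D\) is nef over \(X\). It is then semiample, by the basepoint-free theorem. By hypothesis, \(Y\) is singular.

The ideal \(I\) is invertible on \(Y\setminus\Sigma\), so this open set maps to \(\tX\). The map contracts no divisor and has smooth target, so it is an open embedding. In particular, \(\Sigma\) contains the singular points of \(Y\). If \(a=0\), choose the points \(p_i\) and their charts in \(Y\setminus\Sigma\). Construct \(K\) and \(\alpha\), and let \(K_Y\subset Y\) be the domain bounded by \(L\).

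{\em Step 2: the filling.} Let \(g_l\) be functions on \(X\) which generate \(\OO(-nD)\), and put \(\Phi_D=\frac1n\log\sum|g_l|^2\). Then \(dd^c\Phi_D\) extends to a semipositive form \(\omega_D\) on \(Y\). The difference \(\Phi-\Phi_D\) is smooth on \(Y\setminus\Sigma\) and tends to \(-\infty\) along \(\Sigma\). Let \(\eta\) be a K\"ahler form on \(Y\), restricted from an ambient \(\C^N\times\mathbb P^{N'}\). Set
\[\omega=\omega_D+dd^c\chi_C(\Phi-\Phi_D)+\tau\eta.\]
By \eqref{eq:truncate}, this is K\"ahler for \(\tau>0\). For large \(C\) it equals \(\tom+\tau\eta\) near \(L\) and, if \(a=0\), on the tubes. Changing it near \(L\) by an exact form of size \(O(\tau)\), we can attach an end as in Definition \ref{def:filling}. Fix a small \(\tau\).

Near a singular point, \(Y\) is a hypersurface \(\{h=0\}\subset\C^4\) and \(\omega\) is the restriction of an ambient K\"ahler form. Replace it by \(\{h+\beta(l-c)=0\}\), where \(\beta\) is a cut-off function, \(l\) is a small generic linear function and \(c\) is a small generic constant. This is a smooth symplectic submanifold. If \(c\) is close to the critical value of a Morse critical point of \(h+l\), it contains the corresponding vanishing cycle, a Lagrangian sphere.

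Let \(F\) be the result of doing this at each singular point. Topologically, we have replaced cones on simply-connected links by Milnor fibres, which are 2-connected. The space \(K_Y\) is simply-connected \cite{Tak} and has trivial canonical bundle, so \(F\) is a filling.

Line bundles on \(Y\) are trivial near the singular points, so they define classes in \(H^2(F;\Q)\). By Step 1, their restrictions span \(H^2(L;\Q)\). Hence \(H_2(L;\Q)\to H_2(F;\Q)\) is injective. If \(a>0\), this completes the proof.

{\em Step 3: algebraic independence.} Suppose that \(a=0\). Let \(A_i\in H_2(F;\Q)\) be the class of \(\Pi_i\), capped in \(L\). The class of \(\OO(E_j)\) vanishes on \(H_2(L;\Q)\) and takes the value \(\delta_{ij}\) on \(A_i\). So the \(A_i\) are linearly independent modulo \(H_2(L;\Q)\).

The area of \(\Pi_i\) is \(\delta+O(\tau)\), with \(\delta<\hbar/2\). By Lemma \ref{lma:plane}, every other plane asymptotic to \(\gamma_i\) has area greater than \(\hbar\). By \eqref{eq:eta}, the exponent \(\omega(A)\) of such a plane equals its area plus a constant depending on \(i\), up to a uniform error \(O(\tau)\). Therefore
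\[\aug_F(t_i)=\pm q^{A_i}T^{\omega(A_i)}+\text{higher powers of }T.\]
The leading coefficient of \(\aug_F(q^A\prod t_i^{n_i})\) is thus \(\pm q^{A+\sum n_iA_i}\). Distinct monomials of \(\RR\) give distinct elements of the group \(H_2(F;\Q)\), so these leading coefficients cannot cancel. Hence \(\aug_F\) is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that \(X\) has a projective crepant resolution. Then \(X\) is canonical and Gorenstein, so \(H_1(L;\Z)\) is finite and \(c_1(\xi)=0\) in \(H^2(L;\Z)\). By Theorem \ref{thm:mclean}, \(X'\) is canonical.

The canonical bundle of \(X'\setminus P'\) is torsion, and hence flat. As \(H_1(L;\Z)\) is finite, a flat line bundle is determined by its integral Chern class. So this bundle is trivial and \(X'\) is Gorenstein.

Suppose that \(X'\) has no projective crepant resolution. Take \(\alpha\) and \(F\) from Proposition \ref{prop:generic}, applied to \(X'\). Theorem \ref{thm:vanishing}, applied to \(X\), gives a filling \(F'\) of the same \((L,\alpha)\) with \(\HF^0(F')=0\). Proposition \ref{prop:universal} then gives \(\HF^0(F)=0\), which contradicts Lemma \ref{lma:sphere}.
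\end{proof}

\section{Proof of Theorem \ref{thm:cdv}}

\subsection{Calculating \(\SH^1\)}

The minimal discrepancy of an isolated cDV singularity is \(a=1\) \cite{Mar}. Take \(\alpha\) from Proposition \ref{prop:form}. Every orbit has \(\mu\geq2\), and \(k\) is the number of divisors of discrepancy 1. The completed Milnor fibre is a filling with \(\eta=0\).

Use the Hamiltonians of Section \ref{sct:universal} without the dip, and let \(C_+^*\) be the complex over \(\C\) generated by the nonconstant orbits. A Reeb orbit gives generators of degrees \(3-\mu\) and \(2-\mu\). So \(C_+^j=0\) for \(j\geq2\), and \(C_+^1\) has a basis \(x_1,\ldots,x_k\), with \(x_i\) lying over \(\gamma_i\). Since \(H^1(V)=H^2(V)=0\) and \(\lambda\) is large,
\[\SH^1(V;\C)=\operatorname{coker}(d\colon C_+^0\to C_+^1).\]
There are no orbits of index zero. By Step 3 of Proposition \ref{prop:universal}, for large \(\nu\) the map \(d\) counts unpunctured cylinders in the symplectisation. We must show that \(d=0\).

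To do this we replace \(V\) with the completed log resolution \(W=K\cup([1,\infty)\times L)\). Say that a plane in \(W\) has {\em type \(j\)} if its intersection number is 1 with \(E_j\) and 0 with the other components.

For \(j\leq k\), consider solutions of Floer's equation for \(H_\nu\) in \(W\) which have input \(x\) and converge to a point of \(E_j\) as \(s\to-\infty\). Since \(H_\nu=0\) near \(E\), these extend to planes, and we require them to have type \(j\). Modulo translation, they form a space of dimension
\[6-(\deg x+2a_j)-2-1=1-\deg x.\]
Counting them defines \(\Theta_j\colon C_+^1\to\C\).

\begin{lem}\label{lma:cocycle}
For large \(\nu\), these counts are finite and \(\Theta_j\circ d=0\).
\end{lem}
\begin{proof}
The type fixes the energy, so we need only list the degenerations. Sphere bubbling has codimension at least two, because a 6-manifold is semipositive. This includes bubbling at the point mapped to \(E_j\).

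Suppose that a solution passes through a nearly constant loop on the plateau. Apply \eqref{eq:stokes}, cutting at \(r=1\), to the part between this loop and \(E_j\). That part has almost no energy in the end. By monotonicity it stays near \(K\), where the equation is the holomorphic curve equation. So breaking on the plateau is ordinary sphere bubbling.

Finally, a cylinder between nonconstant orbits may break off. Its area in \(K\) is bounded independently of \(\nu\). Its input has degree at least 0 and its output has degree at most 1. Letting \(\nu\to\infty\) and applying \eqref{eq:index} to the top level, we see that these degrees are 0 and 1 and that there are no punctures. So it is one of the cylinders counted by \(d\).

Thus the zero-dimensional spaces are compact, and the ends of the one-dimensional spaces are counted by \(\Theta_j\circ d\).
\end{proof}

\begin{lem}\label{lma:triangular}
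If \(H\) and \(J\) are suitable small perturbations of the radial Hamiltonian and the cylindrical structure, then the matrix \(\Theta_j(x_i)\) is invertible for large \(\nu\).
\end{lem}
\begin{proof}
Let \(\nu\to\infty\). The top level of a limit is a cylinder with input \(x_i\), asymptotic at \(s=-\infty\) to a Reeb orbit \(\gamma\), possibly with further negative punctures \(\gamma'\). Such cylinders form a space of dimension \(3-\mu(\gamma)-\sum\mu(\gamma')\), on which translation acts freely. So \(\gamma=\gamma_l\) for some \(l\), and there are no further punctures. A nontrivial curve in the symplectisation with positive end \(\gamma_l\) and some negative end has index at most zero, so there are no intermediate levels. By gluing,
\[\Theta_j(x_i)=\sum_l m_{il}\,n_{lj},\]
where \(m_{il}\) counts these cylinders and \(n_{lj}\) counts holomorphic planes of type \(j\) asymptotic to \(\gamma_l\).

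The period of \(\gamma_l\) is \(w_l+\delta\). By Stokes' theorem, such a plane has area \(\delta+w_l-w_j\). So \(n_{lj}=0\) if \(w_l<w_j\). If \(w_l=w_j\), Lemma \ref{lma:plane} gives \(n_{lj}=\pm\delta_{lj}\).

Now suppose that \(w_i\leq w_l\), and let the perturbation of the radial data tend to zero, as in \cite{BO2}. The cylinders counted by \(m_{il}\) converge to configurations of \(d\alpha\)-area \(w_i-w_l\). This must be zero, so the limit lies over \(\gamma_i\) and \(l=i\).

Choose the perturbation to preserve the cylinder over \(\gamma_i\). The normal operator along it is invertible, since \(\gamma_i\) is nondegenerate, so all the solutions lie in that cylinder. Hence \(m_{ii}\) is the corresponding count for a circle. Filling the circle with a disc identifies this count with the coefficient of the unit in the differential of the only generator of degree \(-1\). It is \(\pm1\), because the integral symplectic cohomology of the disc vanishes.

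Ordering the indices by \(w_i\), we see that both matrices are triangular with diagonal entries \(\pm1\).
\end{proof}

Together, the two lemmas give \(d=0\). So \(\dim\SH^1(V;\C)=k\).

\subsection{Counting divisors}

It remains to compare \(k\) with \(b_2(L)\). Let \(Y\to X\) be any small \(\Q\)-factorialisation of the analytic germ; one exists by \cite[Theorem 6.25]{KM}. Its exceptional set is a union of \(\ell\) rational curves. Since the singularity is rational,
\[\ell=\rk\operatorname{Pic}(Y)=\rk\operatorname{Cl}(X)=b_2(L).\]
Discrepancies over \(X\) and over \(Y\) agree. We sort the divisors of discrepancy 1 by their centres on \(Y\):
\begin{itemize}
\item each exceptional curve is the centre of exactly one, obtained by blowing up its generic point;
\item no smooth point is the centre of one;
\item each singular point is an isolated cDV point, so is the centre of at least one \cite{Mar}.
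\end{itemize}
Thus \(k\geq b_2(L)\), with equality exactly when \(Y\) is smooth. A small resolution, if there is one, may itself be taken as \(Y\). This proves Theorem \ref{thm:cdv}.\qed

\begin{thebibliography}{99}

\bibitem{APZ} N.~Adaloglou, F.~Pasquotto and A.~Zanardini. Symplectic cohomology of quasihomogeneous \(cA_n\) singularities. arXiv:2404.17301, 2024.

\bibitem{Art} M.~Artin. Algebraic approximation of structures over complete local rings. {\em Publ. Math. IH\'ES}, 36, 1969.

\bibitem{BSV} M.~S.~Borman, N.~Sheridan and U.~Varolgunes. Quantum cohomology as a deformation of symplectic cohomology. {\em J. Fixed Point Theory Appl.}, 24, 2022. arXiv:2108.08391.

\bibitem{BEHWZ} F.~Bourgeois, Y.~Eliashberg, H.~Hofer, K.~Wysocki and E.~Zehnder. Compactness results in symplectic field theory. {\em Geom. Topol.}, 7, 2003.

\bibitem{BO} F.~Bourgeois and A.~Oancea. An exact sequence for contact- and symplectic homology. {\em Invent. Math.}, 175, 2009.

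\bibitem{BO2} F.~Bourgeois and A.~Oancea. Symplectic homology, autonomous Hamiltonians, and Morse--Bott moduli spaces. {\em Duke Math. J.}, 146, 2009.

\bibitem{CO} K.~Cieliebak and A.~Oancea. Symplectic homology and the Eilenberg--Steenrod axioms. {\em Algebr. Geom. Topol.}, 18, 2018.

\bibitem{EGH} Y.~Eliashberg, A.~Givental and H.~Hofer. Introduction to symplectic field theory. {\em Geom. Funct. Anal.}, Special Volume, 2000.

\bibitem{EP} M.~Entov and L.~Polterovich. Rigid subsets of symplectic manifolds. {\em Compos. Math.}, 145, 2009.

\bibitem{EL} J.~D.~Evans and Y.~Lekili. Symplectic cohomology of compound Du Val singularities. arXiv:2104.11713, 2021.

\bibitem{Fish} J.~W.~Fish. Target-local Gromov compactness. {\em Geom. Topol.}, 15, 2011.

\bibitem{GP} S.~Ganatra and D.~Pomerleano. A log PSS morphism with applications to Lagrangian embeddings. {\em J. Topol.}, 14, 2021.

\bibitem{GS} E.~Gathercole and B.~Simeonov. On the symplectic cohomology of orbifold divisor complements. arXiv:2611.14449, 2026.

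\bibitem{GM} M.~Goresky and R.~MacPherson. On the topology of complex algebraic maps. In {\em Algebraic geometry (La R\'abida, 1981)}, Lecture Notes in Math. 961. Springer, 1982.

\bibitem{HS} H.~Hofer and D.~Salamon. Floer homology and Novikov rings. In {\em The Floer memorial volume}. Birkh\"auser, 1995.

\bibitem{KM} J.~Koll\'ar and S.~Mori. {\em Birational geometry of algebraic varieties}. Cambridge University Press, 1998.

\bibitem{Mar} D.~Markushevich. Minimal discrepancy for a terminal cDV singularity is 1. {\em J. Math. Sci. Univ. Tokyo}, 3, 1996.

\bibitem{MNW} P.~Massot, K.~Niederkr\"uger and C.~Wendl. Weak and strong fillability of higher dimensional contact manifolds. {\em Invent. Math.}, 192, 2013.

\bibitem{McL12} M.~McLean. The growth rate of symplectic homology and affine varieties. {\em Geom. Funct. Anal.}, 22, 2012.

\bibitem{McL16} M.~McLean. Reeb orbits and the minimal discrepancy of an isolated singularity. {\em Invent. Math.}, 204, 2016.

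\bibitem{McL20} M.~McLean. Birational Calabi--Yau manifolds have the same small quantum products. {\em Ann. of Math.}, 191, 2020.

\bibitem{MR} M.~McLean and A.~F.~Ritter. The McKay correspondence for isolated singularities via Floer theory. {\em J. Differential Geom.}, 124, 2023.

\bibitem{Mum} D.~Mumford. The topology of normal singularities of an algebraic surface and a criterion for simplicity. {\em Publ. Math. IH\'ES}, 9, 1961.

\bibitem{Pet} C.~Peters. On isolated hypersurface singularities: algebra-geometric and symplectic aspects. arXiv:2405.03475, 2024.

\bibitem{Rit} A.~F.~Ritter. Deformations of symplectic cohomology and exact Lagrangians in ALE spaces. {\em Geom. Funct. Anal.}, 20, 2010.

\bibitem{Tak} S.~Takayama. Local simple connectedness of resolutions of log-terminal singularities. {\em Internat. J. Math.}, 14, 2003.

\bibitem{Wall} C.~T.~C.~Wall. Geometrical connectivity I. {\em J. London Math. Soc. (2)}, 3, 1971.

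\bibitem{Zhou} Z.~Zhou. Symplectic fillings of asymptotically dynamically convex manifolds I. {\em J. Topol.}, 14, 2021.

\end{thebibliography}

\end{document}
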